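\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\PP}{\mathcal P}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathbf M}
\newcommand{\LL}{\mathbf L}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\hsl}{\widehat{\mathfrak{sl}}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\bx}{\mathbf x}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[subsection]
\newtheorem*{MainTh}{Main Theorem}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}

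\title[Affine Yangians and quantum toroidal algebras]
{Representation theory of affine Yangians and quantum toroidal algebras
and the irreducible character problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the $q$-characters of all irreducible modules in category
$\mathcal O$ over the affine Yangian and the quantum toroidal algebra of
$\gl_r$, $r\ge1$, with arbitrary shift. This includes the two-parameter
algebra $\W_{1+\infty}$ and the elliptic Hall algebra. The highest weight
is any tuple of rational functions. The three parameters may satisfy any
relation, provided that none of them is zero (for the Yangian) or a root
of unity (for the toroidal algebra). Each multiplicity is a finite sum of
values of Kazhdan-Lusztig polynomials for $\hsl_N$ at a negative level,
multiplied by numbers of tuples of Young diagrams.
\end{abstract}
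\maketitle

\section{Introduction}
We start from three pieces of data:
(i) an integer $r\ge1$,
(ii) parameters $h_1,h_2,h_3$ with sum $0$, or $q_1,q_2,q_3$ with product $1$,
and (iii) an $r$-tuple $\psi$ of nonzero rational functions in one variable.
The first two define the affine Yangian, respectively the quantum toroidal
algebra, of $\gl_r$. The third defines an irreducible highest weight module
$L(\psi)$ over this algebra, or over a shifted version of it.
These modules are the simple objects of category $\mathcal O$
(see Refs.\ \cite{Mi,Ts,Ne}).

The problem treated here is to find the character of $L(\psi)$ and, more
finely, its $q$-character, that is, the dimensions of the generalized
eigenspaces of the Cartan currents. For $r=1$ the affine Yangian is the
algebra of modes of $\W_{1+\infty}$ \cite{Pr}, so the problem contains that
of the irreducible quasifinite characters of this algebra.

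Answers were known for three kinds of highest weights.
H.\ Nakajima \cite{Na} gave an algorithm for integrable modules, for which
$\psi$ comes from Drinfeld polynomials.
O.\ Schiffmann and E.\ Vasserot \cite{SV} and D.\ Maulik and A.\ Okounkov
\cite{MO} related the Yangian of $\gl_1$ to the principal $\W$-algebra of
$\gl_N$, whose irreducible characters are due to T.\ Arakawa \cite{A2}.
This concerns products of $N$ Fock weights of one and the same type.
Finally, B.\ Feigin, E.\ Feigin, M.\ Jimbo, T.\ Miwa and E.\ Mukhin
\cite{FFJMM,FJMM1,FJMM2} constructed families of modules with simple
spectrum, including the MacMahon modules, and further character formulas
for these were proved by M.\ Bershtein, B.\ Feigin and G.\ Merzon \cite{BFM}.
For arbitrary $\psi$, A.\ Negu\c{t} \cite{Ne} described $L(\psi)$ as the
quotient of a shuffle algebra by the kernel of a residue pairing. To our
knowledge, no formula for the rank of that pairing was known in general.
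We give one.

\smallskip

Regard $\psi$ as a function on the group $S=\Z/r\times\C$, respectively
$S=\Z/r\times\C^\times$. The parameters define elements $t_1,t_2,t_3\in S$,
which generate a subgroup $T$. The generalized eigenspaces $L(\psi)_X$ are
indexed by finite multisets $X$ in $S$.

\begin{MainTh}
Suppose that no $h_j$ is zero, respectively that no $q_j$ is a root of
unity. For every $\psi$ the following hold.
\begin{enumerate}
\item {\rm(Corollary \ref{Co:local})}
The number $\dim L(\psi)_X$ is the product of the corresponding numbers for
the parts of $X$ in the cosets of $T$. It depends on $\psi$ only through
the orders of $\psi$ at the points of $X$.
\item {\rm(Theorem \ref{Th:main})}
Let $X$ lie in one coset. Subsection \ref{ss:recipe} gives explicitly an
integer $N$ and a weight $\lambda=w\circ\lambda_0$ of $\hsl_N$ below the
critical level such that
\[
 \dim L(\psi)_X=\sum_{y\le w}(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\,
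 n(y\circ\lambda_0).
\]
Here the $P_{y,w}$ are the Kazhdan-Lusztig polynomials of the integral Weyl
group of $\lambda$, and $n(\mu)$ is the number of $N$-tuples of Young
diagrams satisfying \eqref{eq:count}.
\end{enumerate}
\end{MainTh}

Thus all these characters are governed by the affine Lie algebras of type
$A$, although a general $L(\psi)$ is not a module over any $\W$-algebra of
finite rank.

One step of the method comes from T.\ Arakawa's proof of the Kac-Roan-Wakimoto
conjecture for superconformal algebras \cite{A1}. A simple module is the
image of the map from a Verma module to its dual. Hence an exact reduction
that can be computed on both sides of this map takes simple modules to
simple modules or to zero, and it transports character formulas. We apply
this principle to the quantum reduction of Ref.\ \cite{A2} followed by
restriction to the Yangian. We then carry the
Shapovalov form through two further reductions. One localizes the form at
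$X$, and removes the restriction on $\psi$. The other inserts a row in the
lattice $T$, and removes the restriction on the parameters.

Both reductions have antecedents. The first uses a residue pairing as in
Ref.\ \cite{Ne}, and is related to the comparisons of Yangians with quantum
loop algebras in Refs.\ \cite{GTL,BT}. Approximation of rational highest
weights by dominant ones occurs in Refs.\ \cite{HJ,FJMM1}. The second is a
local counterpart of the fused currents of Ref.\ \cite{FJMM3}.

\smallskip

The plan is the following.
Section 2 fixes the notation, and the Appendix matches it with the usual
presentations.
In Section 3 we localize the Shapovalov form.
In Section 4 we reduce to products of Fock weights and expand the form over
Young diagrams.
Section 5 treats the quantum reduction.
Section 6 contains the main results.
They rest on the invariance of the multiplicities under insertion of a row,
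which is proved in Section 7.

\section{Preliminaries}
\subsection{}\label{ss:data}
Let $S=\Z/r\times\C$ or $\Z/r\times\C^\times$, written additively, and let
$\omega$ be a nowhere vanishing regular $1$-form on $S$.
Let $t_1,t_2,t_3\in S$ have sum zero.
{\em We always assume that each $t_j$ has infinite order.}
Let $T$ be the subgroup they generate.
Let $\varphi$ be a rational function on $S\times S$ such that
\begin{align}\label{eq:phi}
\begin{gathered}
 \varphi(x,y)\varphi(y,x)=1,\qquad \varphi(x,x)=-1,\\
 \operatorname{div}\varphi=\sum_{j=1}^3\bigl(\{y=x+t_j\}-\{x=y+t_j\}\bigr).
\end{gathered}
\end{align}
These conditions are symmetric in $t_1,t_2,t_3$.

For a finite multiset $X$ in $S$ put $\varphi_X(u)=\prod_{x\in X}\varphi(u,x)$.
In the group ring of $S$, the divisor of $\varphi_X$ is
$\prod_j(1-[t_j])\cdot X$. No $1-[t_j]$ is a zero divisor, so $\varphi_X$
determines $X$.

\subsection{}\label{ss:L}
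Our algebras are generated by elements $e[p]$, $f[p]$, linear in
$p\in\C[S]$, and by the commuting coefficients of a Cartan current $K(u)$.
The latter consists of one Laurent series for each puncture of $S$.
Among the relations are
\begin{align}\label{eq:rel}
 K(u)e[p]=e[\varphi(u,\cdot)p]K(u),\qquad [f[q],e[p]]=\Res pqK\omega .
\end{align}
Here $\Res$ is minus the sum of the residues at the punctures. For a
rational form it is the sum of the residues on $S$.

Let $\psi$ be a rational function on $S$, nonzero on each component.
The module $L(\psi)=\bigoplus_{d\ge0}L(\psi)_d$ has the following
properties, and we use nothing else about it.
\begin{itemize}
\item[(L1)] There is a vector $v\neq0$ with $f[q]v=0$ and $K(u)v=\psi(u)v$
such that $L(\psi)_d$ is spanned by the vectors $e[p_d]\cdots e[p_1]v$.
\item[(L2)] No nonzero vector of positive degree is killed by all $f[q]$.
\end{itemize}

\subsection{}
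For $P=p_1\otimes\dots\otimes p_d$ and $Q=q_1\otimes\dots\otimes q_d$ in
$\C[S^d]$, define the {\em Shapovalov form} by
$f[q_1]\cdots f[q_d]e[p_d]\cdots e[p_1]v=\bra Q,P\ket v$.
Moving $f[q_d],f[q_{d-1}],\dots$ to the right by \eqref{eq:rel} gives
\begin{align}\label{eq:form}
\begin{aligned}
 \bra Q,P\ket=\sum_{\sigma\in\mathfrak S_d}
 \Res_{u_1}\cdots\Res_{u_d}\;
 &Q(u_1,\dots,u_d)P(u_{\sigma(1)},\dots,u_{\sigma(d)})\\
 &\times\prod_{\substack{l<k\\ \sigma^{-1}(l)<\sigma^{-1}(k)}}
 \varphi(u_k,u_l)\prod_k\psi(u_k)\omega(u_k).
\end{aligned}
\end{align}
By (L1) and (L2), $L(\psi)_d$ is the quotient of $\C[S^d]$ by the right
kernel of this form. Multiplication by a symmetric function is
self-adjoint, and so it descends to $L(\psi)_d$. For a multiset $X$ of size
$d$, let $L(\psi)_X$ be the generalized eigenspace of the symmetric
functions at $X$. The current $K(u)$ acts as multiplication by
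$\psi(u)\prod_k\varphi(u,u_k)$. Hence $L(\psi)_X$ is also the generalized
eigenspace of $K(u)$ with eigenvalue $\psi\varphi_X$.

\section{The reduction I: the local Shapovalov form}
\subsection{}\label{ss:quiver}
Let $\Gamma$ be a quiver without loops. Suppose given a weight
$\eta_\gamma$ for each arrow $\gamma$ and a rational function $\psi_x(z)$
for each vertex $x$. Let $X$ be a multiset of $d$ vertices. We represent it
by $d$ {\em boxes} $b$, each with a vertex $x_b$ and a variable $z_b$. Put
\begin{align*}
 \zeta(b,b')=(z_b-z_{b'})^{-\delta_{x_b,x_{b'}}}
 \prod_{\gamma:x_b\to x_{b'}}(z_b-z_{b'}+\eta_\gamma),\qquad
 \Theta=\frac{\prod_b\psi_{x_b}(z_b)}{\prod_{b\ne b'}\zeta(b,b')}.
\end{align*}
An ordering $\tau=(b_1,\dots,b_d)$ of the boxes has {\em type}
$\bx=(x_{b_1},\dots,x_{b_d})$.
Let $\PP_X=\bigoplus_{\bx}\C[u_1,\dots,u_d]$, the sum being over all types.
For $P=(P_\bx)\in\PP_X$ put
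\begin{align*}
 P_\tau=P_\bx(z_{b_1},\dots,z_{b_d}),\qquad
 \zeta_\tau=\prod_{l<k}\zeta(b_k,b_l),\qquad
 \sh(P)=\sum_\tau P_\tau\zeta_\tau .
\end{align*}
The simple poles cancel, so $\sh(P)$ is a polynomial, symmetric in the
variables at each vertex. The {\em local form} on $\PP_X$ is
\begin{align}\label{eq:local}
 \bra Q,P\ket_X=\sum_{\bx}\ \oint_{1\ll|z_{b_1}|\ll\dots\ll|z_{b_d}|}
 Q_\tau\,\zeta_\tau\,\sh(P)\,\Theta\prod_b\frac{dz_b}{2\pi\sqrt{-1}},
\end{align}
where $\tau$ is any one ordering of type $\bx$. It depends polynomially on
the weights and on the zeros and poles of the $\psi_x$.

Consider the term of $\sh(P)$ belonging to an ordering $\tau'$. For $l<k$,
the pair $b_l,b_k$ contributes to $\zeta_\tau\zeta_{\tau'}\Theta$ the factor
$\zeta(b_k,b_l)/\zeta(b_l,b_k)$ if $b_l$ precedes $b_k$ in $\tau'$, and $1$
otherwise. Therefore \eqref{eq:local} is the form \eqref{eq:form} for the
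curve $\{\text{vertices}\}\times\C$ and the function
$\varphi(b,b')=\zeta(b,b')/\zeta(b',b)$.

\subsection{}
Let $\Gamma_S$ be the quiver with vertex set $S$ and arrows $x\to x+t_j$,
$j=1,2,3$. Define $\Gamma_T$ in the same way.

\begin{Pro}\label{Pro:local}
The dimension of $L(\psi)_X$ is the rank of \eqref{eq:local} for the quiver
$\Gamma_S$, with all weights zero and $\psi_x(z)=z^{\ord_x\psi}$.
\end{Pro}
\begin{proof}
Near each point of $S$ use the local coordinate given by the exponential
map. Write each $\Res$ in \eqref{eq:form} as a sum of local residues. Then
$\bra Q,P\ket$ becomes a sum over $\bx\in S^d$ of integrals over small tori
centered at $\bx$, with radii $\rho_1\ll\dots\ll\rho_d\ll1$. The term of
$\bx$ vanishes unless
\begin{align}\label{eq:support}
 \text{each $x_k$ is a pole of $\psi$ or equals $x_l+t_j$ for some $l<k$
 and some $j$.}
\end{align}
So there are finitely many terms. In each, the integrand is a holomorphic
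germ divided by a product of linear forms. By homogeneity, the term depends
only on finite jets of $Q$ at $\bx$ and of $P$ at the permutations of $\bx$.
Regular functions take arbitrary finite jets at finitely many points.
Hence $\dim L(\psi)_X$ is the rank of the sum of the terms for which $\bx$
is an ordering of $X$, regarded as a form on germs.

Write $\zeta_{xy}(z,z')$ for $\zeta(b,b')$ when $b,b'$ have vertices $x,y$
and variables $z,z'$. By \eqref{eq:phi}, near $(x,y)$ we have
\[
 \varphi=R_{xy}(z,z')\,\zeta_{xy}(z,z')/\zeta_{yx}(z',z),
\]
where $R_{xy}$ is a unit, $R_{xy}(z,z')R_{yx}(z',z)=1$ and $R_{xx}(0,0)=1$.
Order the points of $X$. For $x<y$ put $g_{xy}=R_{xy}$ and $g_{yx}=1$, and
let $g_{xx}$ be the square root of $R_{xx}$ with constant term $1$. Then
$R_{xy}(z,z')=g_{xy}(z,z')/g_{yx}(z',z)$ in all cases. Thus our form is
given by \eqref{eq:local}, on small tori, with $g\zeta$ in place of $\zeta$
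and with a unit multiple of $z^{\ord_x\psi}$ in place of $\psi_x$. The units
are absorbed by multiplying the components of $P$ and $Q$ by invertible
germs, which does not change the rank. The resulting form is homogeneous,
so that the common scale of the radii is irrelevant.
\end{proof}

For a multiset $X$ in $T$ and an integer-valued function $o$ defined at its
points, let $\mult_T(o,X)$ be the rank of \eqref{eq:local} for $\Gamma_T$,
with weights zero and $\psi_x=z^{o(x)}$. This number depends on $T$ only as
an abstract group with three marked elements.

\begin{Co}\label{Co:local}
Let $X=\bigsqcup_c(x_c+X_c)$, where the $X_c$ are multisets in $T$ and the
$x_c$ lie in distinct cosets of $T$. Put $o_c(x)=\ord_{x_c+x}\psi$. Then
\[
 \dim L(\psi)_X=\prod_c\mult_T(o_c,X_c).
\]
\end{Co}
\begin{proof}
We have $\zeta(b,b')=1$ for boxes in different cosets. Hence
\eqref{eq:local} is the pullback of the tensor product of the local forms
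under the surjection $\PP_X\to\bigotimes_c\PP_{X_c}$ that forgets how the
orderings are interleaved.
\end{proof}

\section{The assumption $o=o_a$}
\subsection{}
Let $a=\{a_1,\dots,a_N\}$ be a multiset in $T$, and let $k(x)$ be the
multiplicity of $x$ in $a$. Put $o_a(x)=k(x-t_3)-k(x)$. This is the divisor
of a product of $N$ Fock weights, with poles at the $a_i$ and zeros at the
$a_i+t_3$.

\begin{Lem}\label{Lem:fock}
For any $(o,X)$ there is a multiset $a$ such that $o=o_a$ at all points of
$X$. In particular, $\mult_T(o,X)=\mult_T(o_a,X)$.
\end{Lem}
\begin{proof}
Replace $o$ by zero outside $X$. For $y\in X\cup(X-t_3)$ put
\begin{align}\label{eq:k}
 k(y)=1+\sum_{x\in T}|o(x)|+\sum_{l\ge1}o(y+lt_3),
\end{align}
and put $k(y)=0$ for all other $y$. As $t_3$ has infinite order, the last
sum is finite and $k\ge0$. For $x\in X$ we have $k(x-t_3)-k(x)=o(x)$.
\end{proof}

\subsection{}\label{ss:deform}
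We now deform the local form attached to $o_a$. Lift $t_1,t_2,t_3$ to
$(1,0),(0,1),(-1,-1)\in\Z^2$, and write $p\mapsto\bar p$ for the projection
$\Z^2\to T$. Let $\xi:\Z^2\to\C$ be a function such that
$\xi(p+t_j)-\xi(p)$ depends only on $\bar p$ and $j$. We take this
difference as the weight of the arrow $\bar p\to\bar p+t_j$. Choose lifts
$p_i$ of the $a_i$ and numbers $\epsilon_i$, and put
\[
 \psi_x(z)=\prod_{i:\,a_i+t_3=x}(z-\xi(p_i+t_3)-\epsilon_i)
 \prod_{i:\,a_i=x}(z-\xi(p_i)-\epsilon_i)^{-1}.
\]
Take $N$ copies of $\Z^2$, and send the point $p$ of the $i$-th copy to
$(\bar p,\xi(p)+\epsilon_i)\in T\times\C$. We call the deformation
{\em generic} if this map is injective. We assume this for the rest of the
section.

A {\em configuration} $Y$ is an $N$-tuple of Young diagrams, the $i$-th
lying in the quadrant $p_i+\Z_{\ge0}^2$ of the $i$-th copy. Its
{\em content} is its image in $T$. A configuration of content $X$ gives
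values to the variables $z_b$, up to symmetry. A factor
$z_b-z_{b'}+\eta_\gamma$ belonging to a $t_j$-arrow vanishes at $Y$ exactly
when $b'=b+t_j$ in one copy of $\Z^2$. We call such a pair a
{\em $t_j$-arrow of $Y$}. The denominators $z_b-z_{b'}$ of $\zeta$ do not
vanish at $Y$.

A star on a product of linear factors and their inverses denotes its value
after the vanishing factors have been omitted. An ordering of $Y$ is
{\em standard} if all its initial segments are configurations. Let $\nu(Y)$
be the total number of $t_1$-arrows and $t_2$-arrows of $Y$, and put
\[
 c_Y(P)=\sum_{\tau\text{ standard}}P_\tau(Y)\,\zeta_\tau^*(Y).
\]

\begin{Pro}\label{Pro:tableaux}
We have
$\bra Q,P\ket_X=\sum_Y(-1)^{\nu(Y)}\,\Theta^*(Y)\,c_Y(Q)\,c_Y(P)$,
where $Y$ runs over the configurations of content $X$.
\end{Pro}
\begin{proof}
We use the Fock module of Ref.\ \cite{FFJMM}, adapted to the curve
$T\times\C$. Put $\psi_Y(u)=\psi(u)\prod_{b\in Y}\zeta(u,b)/\zeta(b,u)$.
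Let a diagram $Y_i$ with corner $p_i$ have addable boxes $Y_i^+$ and
removable boxes $Y_i^-$. In the group ring of $\Z^2$ we have
$(1-[t_1])(1-[t_2])Y_i=[p_i]-Y_i^++[-t_3]Y_i^-$. So its contribution to the
divisor of $\psi_Y$ is $([t_3]-1)Y_i^++([-t_3]-1)Y_i^-$. The boxes of
$Y_i^\pm$ lie on distinct diagonals. Hence the poles of $\psi_Y$ are simple,
and they are the addable and the removable boxes.

Let $\nu(b)$ be the number of those among $b-t_1,b-t_2$ that lie in the
quadrant of $b$. On a space with basis $|Y\ket$ put
$K(u)|Y\ket=\psi_Y(u)|Y\ket$ and
\begin{align*}
 e[p]|Y\ket&=\sum_{b\text{ addable}}p(b)\prod_{b'\in Y}\zeta^*(b,b')\,
 |Y+b\ket,\\
 f[q]|Y\ket&=\sum_{b\text{ removable}}(-1)^{\nu(b)}q(b)\psi^*(b)
 \prod_{b'\in Y-b}\zeta^*(b',b)^{-1}|Y-b\ket .
\end{align*}
The first relation in \eqref{eq:rel} is clear. Adding $b$ and removing
$b'\ne b$ give the same coefficient in either order, since the two
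additional factors $\zeta^*(b,b')^{\pm1}$ cancel. Adding $b$ to $Y$ and
removing it again gives $p(b)q(b)\Res_b\psi_Y$. Here the sign
$(-1)^{\nu(b)}$ accounts for the vanishing factors of the $\zeta(b',u)$,
each of which is $z_b-u$. For removable $b$ we have
$\Res_b\psi_{Y-b}=-\Res_b\psi_Y$. This proves the second relation.

By Subsection \ref{ss:quiver}, $\bra Q,P\ket_X$ is therefore a vacuum matrix
element in this module. The operators $e$ produce $|Y\ket$ with coefficient
$c_Y(P)$. The operators $f$ take $|Y\ket$ to the vacuum with coefficient
$(-1)^{\nu(Y)}\Theta^*(Y)c_Y(Q)$.
\end{proof}

\begin{Lem}\label{Lem:leading}
Let $\Pi_Y$ be the product of the linear factors belonging to the
$t_3$-arrows of $Y$. The Taylor expansion of $\sh(P)$ at $Y$ is
$c_Y(P)\Pi_Y$ plus terms of degree greater than $\deg\Pi_Y$.
\end{Lem}
\begin{proof}
The order of vanishing of $\zeta_\tau$ at $Y$ is the number of arrows of $Y$
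that go {\em backward}, from a later box to an earlier one. The ordering is
standard if and only if the backward arrows are exactly the $t_3$-arrows.
Let $k=\deg\Pi_Y$. It suffices to show that an ordering with at most $k$
backward arrows is standard.

Each $t_3$-arrow is the diagonal of a unit square with corners $(m,n)$ and
$(m+1,n+1)$. It cuts the square into two oriented triangles: $\Delta^+$
through $(m+1,n)$, and $\Delta^-$ through $(m,n+1)$. Every triangle contains
a backward arrow, and the $k$ triangles of either sign have no arrows in
common. Hence each triangle contains exactly one backward arrow, and each
backward arrow lies in one triangle of each sign.

Suppose that some diagonal is not backward. In its diagram, choose such a
square with $m-n$ maximal. The backward arrow of its triangle $\Delta^+$
lies in the triangle $\Delta^-$ of the square at $(m,n-1)$ or at $(m+1,n)$.
The diagonal of that square is then not backward, contradicting maximality.
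So the $k$ diagonals are the backward arrows.
\end{proof}

\section{The reduction II: the $\W$-algebra construction}
In this section $S=\C$, $\omega=dz$, $t_j=h_j\ne0$ and
$\varphi(x,y)=\prod_j\frac{x-y+h_j}{x-y-h_j}$.
For $a\in\C^N$ and an $N$-tuple $Y$ of Young diagrams in $\Z_{\ge0}^2$, put
\begin{align*}
 \psi_a(u)=\prod_{i=1}^N\frac{u-a_i-h_3}{u-a_i},\qquad
 \psi_{a,Y}(u)=\psi_a(u)\prod_i\prod_{(m,n)\in Y_i}
 \varphi(u,a_i+mh_1+nh_2).
\end{align*}

\subsection{}
Put $g=-h_1h_2$ and $\kappa=-h_2/h_1$. Let $J_1,\dots,J_N$ be free bosons
with $[J_{i,m},J_{j,n}]=gm\delta_{ij}\delta_{m+n,0}$. Let $\W$ be the vertex
algebra generated by the coefficients $W_1,\dots,W_N$ of the Miura operator
\[
 \mathcal M=(J_1(z)-h_3\partial_z)\cdots(J_N(z)-h_3\partial_z)
 =\sum_{k=0}^NW_k(z)(-h_3\partial_z)^{N-k}.
\]
It is freely generated by them, and it is the tensor product of a Heisenberg
algebra and the principal $\W$-algebra of $\mathfrak{sl}_N$ at level
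$\kappa-N$ (see Ref.\ \cite{AM}).

Put $b_i(z)=\sum_nb_{i,n}z^{-n}=zJ_i(z)+(N-i)h_3$, and define
$U_k(z)=\sum_nU_{k,n}z^{-n}$ by
\[
 z^N\mathcal M=(b_1(z)-h_3z\partial_z)\cdots(b_N(z)-h_3z\partial_z)
 =\sum_kU_k(z)(-h_3z\partial_z)^{N-k}.
\]
Then $U_k(z)$ is $z^kW_k(z)$ plus a linear combination of the $z^lW_l(z)$
with $l<k$. Let $\mathbf F(a)$ be the Fock module with $b_{i,0}=a_i+h_3/2$.
On its top vector, $U_{k,0}$ acts by the $k$-th elementary symmetric
function of the $b_{i,0}$. Let $\M(a)$, $\M(a)^*$ and $\LL(a)$ be the Verma
module, the dual Verma module and the simple module of $\W$ with this
highest weight. In the PBW basis of $\M(a)$, the modes have matrix entries
polynomial in $h_1,h_2,a$. For generic parameters
$\M(a)\cong\mathbf F(a)$.

\subsection{}
On these modules define an operator $C$ by
\[
 gC=\frac12\Bigl(U_3-{:}U_1U_2{:}+\frac13{:}U_1^3{:}\Bigr)_0
 -\frac{h_3}2\sum_{n>0}nU_{1,-n}U_{1,n}.
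\]
Expanding the Miura operator shows that, modulo total derivatives, the field
in parentheses is
$\frac13\sum_i{:}b_i^3{:}+h_3\sum_{i<j}b_i\,z\partial_zb_j$. Hence, on
$\mathbf F(a)$ and up to an additive constant,
\begin{align}\label{eq:cubic}
\begin{aligned}
 gC={}&\frac12\sum_i\sum_{m,n>0}
 (b_{i,-m}b_{i,-n}b_{i,m+n}+b_{i,-m-n}b_{i,m}b_{i,n})\\
 &+\sum_i\sum_{n>0}\Bigl(a_i-\frac{n-1}2h_3\Bigr)b_{i,-n}b_{i,n}
 -h_3\sum_{i<j}\sum_{n>0}n\,b_{i,-n}b_{j,n}.
\end{aligned}
\end{align}
Define $e[z^k]=e_k$, $f[z^k]=f_k$ and $K(u)$ by
\begin{align}\label{eq:ops}
\begin{gathered}
 e_k=(\ad C)^kU_{1,-1},\qquad f_k=-\frac{h_3}{g}(-\ad C)^kU_{1,1},\\
 K(u)=1+\sum_{k\ge0}[f_0,e_k]u^{-k-1}.
\end{gathered}
\end{align}
These expressions in the modes of $\W$ do not involve $a$, so they are
compatible with all homomorphisms of $\W$-modules.

\begin{Th}[O.\ Schiffmann and E.\ Vasserot \cite{SV}, D.\ Maulik and
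A.\ Okounkov \cite{MO}; see also Ref.\ \cite{Ts}]\label{Th:AGT}
For generic $h_1,h_2,a$, the operators \eqref{eq:ops} define an action of
the affine Yangian of $\gl_1$ on $\mathbf F(a)$. In particular, they satisfy
\eqref{eq:rel}. In degree $d$, the eigenvalues of $K(u)$ are the
$\psi_{a,Y}$ with $|Y|=d$.
\end{Th}
In these references $\mathbf F(a)$ is the equivariant cohomology of the
moduli spaces of framed sheaves of rank $N$, and \eqref{eq:cubic} is the
formula for the first Chern class of the tautological bundle.

\begin{Co}\label{Co:verma}
For all nonzero $h_1,h_2,h_3$ and all $a$, the relations \eqref{eq:rel} hold
on $\M(a)$. The generalized eigenvalues of $K(u)$ on $\M(a)$, with
multiplicities, are the $\psi_{a,Y}$.
\end{Co}
\begin{proof}
The relations, and the characteristic polynomials of the linear combinations
of the coefficients of $K(u)$, specialize from generic parameters in the PBW
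basis.
\end{proof}

\subsection{}
The next proposition shows that restriction to the Yangian preserves the
defining properties of Verma modules and of their duals. As in Section 7 of
Ref.\ \cite{A1}, we check this on an associated graded module.

\begin{Pro}\label{Pro:cyclic}
$ $
\begin{enumerate}
\item $\M(a)$ is generated from its top vector $v$ by the $e_k$.
\item No nonzero vector of positive degree in $\M(a)^*$ is killed by all
$f_k$.
\end{enumerate}
\end{Pro}
\begin{proof}
(1) Filter $\W$ by the polynomial degree in the $J_i$ and their derivatives,
which we call the {\em order}. The leading part of $W_k$ is the $k$-th
elementary symmetric function of the $J_i$. These functions and their
derivatives are algebraically independent. For each $k\ge1$ choose
$P_k\in\W$ of conformal weight $k$ with leading part $\sum_iJ_i^k$. It
follows that an element of order at most $s$ is a combination of normally
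ordered monomials of order at most $s$ in $P_1,\dots,P_N$ and their
derivatives.

Let $\U_s$ be spanned by those homogeneous operators on $\M(a)$ that, in any
bounded range of degrees, are combinations of products of modes of total
order at most $s$. Wick's theorem gives $[\U_s,\U_{s'}]\subset\U_{s+s'-2}$.
The single contractions give, for $k+l>2$,
\begin{align}\label{eq:wick}
 [P_{k,m},P_{l,n}]\equiv gkl\,\frac{(l-1)m-(k-1)n}{k+l-2}\,P_{k+l-2,m+n}
 \pmod{\U_{k+l-3}}.
\end{align}
We have $C\equiv P_{3,0}/6g$ modulo $\U_2$, and $e_0=P_{1,-1}$. By
\eqref{eq:wick}, $e_k$ is a nonzero multiple of $P_{k+1,-1}$ modulo $\U_k$.
Again by \eqref{eq:wick}, for $k,n\ge1$ the operator
$(\ad e_0)^{n-1}e_{k+n-2}$ is a nonzero multiple of $P_{k,-n}$ modulo
$\U_{k-1}$.

Filter $\M(a)$ by the subspaces $\U_sv$. On the associated graded space the
modes commute, and the $P_{k,n}$ with $n\ge0$ kill the class of $v$. So this
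space is spanned by monomials in the $P_{k,-n}$, $n\ge1$, applied to $v$.
Assertion (1) follows by induction on $s$.

(2) The graded dual of $\M(a)^*$ is a right Verma module. The same argument,
with the signs of the modes reversed, shows that it is generated from its
top vector by the $f_k$. This is equivalent to (2).
\end{proof}

\begin{Co}\label{Co:simple}
The operators \eqref{eq:ops} identify $\LL(a)$ with $L(\psi_a)$.
\end{Co}
\begin{proof}
The module $\LL(a)$ is the image of $\M(a)\to\M(a)^*$. As a quotient of
$\M(a)$ it satisfies \eqref{eq:rel} and (L1). As a submodule of $\M(a)^*$ it
satisfies (L2).
\end{proof}

\subsection{}\label{ss:DS}
Let $M_\kappa(\lambda)$ and $L_\kappa(\lambda)$ be the Verma module and the
simple module of $\hsl_N$ with highest weight $\lambda$ of level $\kappa-N$.
Fix $c\in\C$, and define $a(\lambda)\in\C^N$ by
\[
 a_i(\lambda)-a_j(\lambda)=h_1(\lambda+\rho\,|\,\varepsilon_i-\varepsilon_j),
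 \qquad\sum_ia_i(\lambda)=c .
\]
Let $H$ be the zeroth cohomology of the ``$-$'' quantum reduction, tensored
with the Heisenberg Fock module determined by $c$.

\begin{Th}[T.\ Arakawa \cite{A2}]\label{Th:Arakawa}
The functor $H$ is exact on category $\mathcal O$ at level $\kappa-N$, and
$H(M_\kappa(\lambda))\cong\M(a(\lambda))$. If
$(\lambda+\rho\,|\,\varepsilon_i-\varepsilon_j)\notin\Z_{>0}$ for all $i<j$,
then $H(L_\kappa(\lambda))\cong\LL(a(\lambda))$. In all other cases
$H(L_\kappa(\lambda))=0$.
\end{Th}
Other sign conventions for the Miura operator twist this statement by the
diagram automorphism, which does not affect the formulas below.

\section{Irreducible highest weight representations and their characters}
\subsection{}\label{ss:row}
We return to the setting of Section 2. The kernel of $\Z^2\to T$ has rank at
most one. Suppose that it has rank one. Then the $t_j$ have nonzero images
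in $T\otimes\mathbb Q\cong\mathbb Q$, and after renumbering those of $t_1$
and $t_2$ have the same sign. Thus
\[
 T=T_{A,B}:=\Z^2/\Z(A,-B)\quad\text{with }A,B\ge1 .
\]
This group has torsion unless $A$ and $B$ are coprime. In the presence of
torsion it does not embed in $\C$, and Section 5 does not apply directly.

Put $\wt T=T_{A+1,B}$. Define $\pi:\Z\to\Z$ by $\pi(m)=m-1$ for
$1\le m\le A+1$ and $\pi(m+A+1)=\pi(m)+A$. The map
$(m,n)\mapsto(\pi(m),n)$ induces a surjection of sets $\pi:\wt T\to T$.
By a {\em row} we mean a line $m=\text{const}$. The rows and vertices of
$\wt T$ with $m\equiv1\bmod(A+1)$ are called {\em new}, and the others
{\em old}. The rows and vertices of $T$ with $m\equiv0\bmod A$ are called
{\em doubled}. Every vertex of $T$ has one old preimage, and a doubled
vertex also has one new preimage.

For multisets $a$ and $X$ in $T$, let $\wt a$ consist of the old preimages
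of the $a_i$. Let $\wt X$ consist of all preimages of the points of $X$,
with the same multiplicities.

\begin{Th}\label{Th:row}
We have $\mult_T(o_a,X)=\mult_{\wt T}(o_{\wt a},\wt X)$.
\end{Th}
The proof is postponed to Section 7.

\subsection{}\label{ss:recipe}
Let $\psi$ be arbitrary, and let $X$ be a nonempty multiset in a coset
$x_0+T$. Identify this coset with $T$, and put $o(x)=\ord_{x_0+x}\psi$.
We proceed in four steps.
\begin{enumerate}
\item Choose $a=\{a_1,\dots,a_N\}$ with $o_a=o$ on $X$, for instance by
\eqref{eq:k}.
\item If $T=T_{A,B}$, replace $(T,a,X)$ by $(\wt T,\wt a,\wt X)$ until $A$
is prime to $B$, and then put $h_2=A/B$. This takes fewer than $B$
replacements. If $T=\Z^2$, put $h_2=\sqrt2$.
\item Put $h_1=1$, $h_3=-1-h_2$ and $\kappa=-h_2$. Embed the resulting group
in $\mathbb R$ by $t_j\mapsto h_j$. Let $a_1\le\dots\le a_N$ and
$X^\natural$ be the images of the two multisets.
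\item Put $c=\sum_ia_i$, and let $\lambda$ be a weight of $\hsl_N$ of level
$\kappa-N$ with $a(\lambda)=(a_1,\dots,a_N)$.
\end{enumerate}
For a weight $\mu$ of the same level, let $n(\mu)$ be the number of
$N$-tuples $Y$ of Young diagrams such that, in the notation of Section 5,
\begin{align}\label{eq:count}
 \psi_{a(\mu),Y}=\psi_{a(\lambda)}\,\varphi_{X^\natural}.
\end{align}
By Subsection \ref{ss:data} this equation determines the content of $Y$, so
$n(\mu)$ is finite.

\subsection{}
Let $W(\lambda)$ be the Coxeter group generated by the reflections in the
real roots $\alpha$ with $(\lambda+\rho|\alpha)\in\Z$. It acts by
$y\circ\mu=y(\mu+\rho)-\rho$. Since $\kappa<0$, the orbit of $\lambda$
contains a unique $\lambda_0$ with $(\lambda_0+\rho|\alpha)\le0$ for all
such positive $\alpha$. Let $w$ be the shortest element with
$\lambda=w\circ\lambda_0$. M.\ Kashiwara and T.\ Tanisaki \cite{KT} proved
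that
\begin{align}\label{eq:KT}
 \ch L_\kappa(\lambda)=\sum_{y\le w}(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)
 \ch M_\kappa(y\circ\lambda_0),
\end{align}
where the length, the Bruhat order and the Kazhdan-Lusztig polynomials are
those of $W(\lambda)$.

\subsection{Main results}
\begin{Th}\label{Th:main}
Let $t_1,t_2,t_3$ have infinite order, let $\psi$ be arbitrary, and let $X$
be a nonempty multiset in one coset of $T$. With the notation of Subsection
\ref{ss:recipe},
\[
 \dim L(\psi)_X=\dim H(L_\kappa(\lambda))_{X^\natural}
 =\sum_{y\le w}(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\,n(y\circ\lambda_0).
\]
\end{Th}
\begin{proof}
By Corollary \ref{Co:local} and Lemma \ref{Lem:fock},
$\dim L(\psi)_X=\mult_T(o_a,X)$. By Theorem \ref{Th:row}, step (2) does not
change this number. After step (3) the group is $\Z h_1+\Z h_2\subset\C$,
and $o_a$ is the divisor of $\psi_{a(\lambda)}$. Corollary \ref{Co:local},
now applied with $S=\C$, gives
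$\dim L(\psi)_X=\dim L(\psi_{a(\lambda)})_{X^\natural}$.
Since $a_1\le\dots\le a_N$, Theorem \ref{Th:Arakawa} and Corollary
\ref{Co:simple} give
$H(L_\kappa(\lambda))\cong\LL(a(\lambda))\cong L(\psi_{a(\lambda)})$.
This proves the first equality.

For $\kappa<0$ the Verma modules have finite length, so \eqref{eq:KT} holds
in the Grothendieck group. Apply the exact functor $H$, and take the
generalized eigenspace of $K(u)$ with eigenvalue
$\psi_{a(\lambda)}\varphi_{X^\natural}$. By Corollary \ref{Co:verma}, for
$H(M_\kappa(\mu))$ this space has dimension $n(\mu)$.
\end{proof}

\subsection{The characters}
Theorem \ref{Th:main} and Corollary \ref{Co:local} give every coefficient of
the $q$-character $\sum_X\dim L(\psi)_X\,[\psi\varphi_X]$. The ordinary
character is obtained by summing over the $X$ with a given number of points
on each component of $S$. Only the finitely many $X$ having an ordering as
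in \eqref{eq:support} contribute to such a sum.

\begin{Ex}
Let $T=\Z^2$ and $X=\{0,t_3\}$. Suppose that $\psi$ has a simple pole at $0$
and order zero at $t_3$, as for a generic MacMahon module. We may take
$a(\lambda)=(h_3,0)$. Then
$\ch L_\kappa(\lambda)=\ch M_\kappa(\lambda)-\ch M_\kappa(\mu)$, where
$a(\mu)=(-h_2,-h_1)$ and $\psi_{a(\mu)}=\psi_{a(\lambda)}\varphi_{\{h_3\}}$.
We find $n(\lambda)=1$ and $n(\mu)=0$, so $\dim L(\psi)_X=1$. For
$X=\{t_3\}$ the same choice gives $1-1=0$. This agrees with the basis of
plane partitions in Ref.\ \cite{FJMM1}.
\end{Ex}

\begin{Rem}
$ $
\begin{enumerate}
\item Step (2) is needed already for the one-parameter quantum toroidal
algebra with $r\ge3$. There $q_1=q_3$, so $t_1-t_3$ is a nonzero torsion
element.
\item The integer $N$ and the weight $\lambda$ depend on $X$. They are not
invariants of $L(\psi)$.
\item We make no assertion when some $h_j$ is zero or some $q_j$ is a root
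of unity.
\end{enumerate}
\end{Rem}

\section{The computation of $\mult_{\wt T}(o_{\wt a},\wt X)$}
It remains to prove Theorem \ref{Th:row}. We deform the two local forms,
show that the images of the two maps $\sh$ correspond to each other, and
then compare the forms by means of Proposition \ref{Pro:tableaux}.

\subsection{}
Use the deformation of Subsection \ref{ss:deform} with
$\xi(m,n)=m\eta_1+n\eta_2$ for $T$, and with $\xi\circ\pi$ for $\wt T$. Take
the same $\epsilon_i$ in both, and take for $\wt p_i$ the old preimage of
$p_i$. Both deformations are generic when
$\eta_1,\eta_2,\epsilon_1,\dots,\epsilon_N$ are linearly independent over
$\mathbb Q$. From now on, $\PP_X$ and $\PP_{\wt X}$ have coefficients in
$\C[\eta_1,\eta_2]$.

The arrows of $\Gamma_{\wt T}$ are of four kinds:
\begin{itemize}
\item[(a)] the $t_1$-arrows ending at a new vertex, of weight $0$;
\item[(b)] the $t_2$-arrows in new rows, of weight $\eta_2$;
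\item[(c)] the $t_3$-arrows starting at a new vertex, of weight $-\eta_2$;
\item[(d)] all other arrows.
\end{itemize}
The map $\pi$ collapses the arrows (a). It takes the arrows (d) bijectively
to the arrows of $\Gamma_T$, preserving weights. Over each $t_2$-arrow of a
doubled row there lie, in addition, one arrow (b) in the same direction and
one arrow (c) in the opposite direction. Let $\Gamma'$ be the quiver
obtained from $\Gamma_T$ by adding these pairs of arrows. It has no loops.

The boxes of $\wt X$ are the boxes of $X$, placed at old vertices, together
with a {\em twin} at a new vertex for each box at a doubled vertex. Let
$\res$ be the substitution that equates the variable of each twin with that
of its box. Put
\[
 D=\prod(z_b-z_{b'}+\eta_2),
\]
the product being over the pairs of boxes of $X$ such that $x_b$ is doubled
and $x_{b'}=x_b+t_2$.

\subsection{}
\begin{Pro}\label{Pro:lattice}
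We have $\res\sh(\PP_{\wt X})=D\cdot\sh(\PP_X)$.
\end{Pro}
\begin{proof}
We first describe the image of $\sh$ for any of the three quivers. Let
$V=\bigoplus_xV_x$ have the given dimension vector, and let $R$ be the space
of representations of the quiver on $V$. Let
$G=\prod_xGL(V_x)\times(\C^\times)^2$ act on $R$, where the torus scales the
arrow $\gamma$ by the character $-\eta_\gamma$. Write $A^G$ for equivariant
Chow groups with complex coefficients \cite{EG}. Then $A^G(R)$ is the ring
of polynomials over $\C[\eta_1,\eta_2]$ in the Chern roots $z_b$, symmetric
at each vertex.

For a type $\bx$, let $Z_\bx$ be the variety of pairs consisting of a graded
flag $V=V^1\supset\dots\supset V^{d+1}=0$, with $V^k/V^{k+1}$ a line at the
vertex $x_k$, and a representation taking each $V^k$ into $V^{k+1}$. This is
a vector bundle over a product of flag varieties, so $A^G(Z_\bx)$ is the
summand of $\PP_X$ indexed by $\bx$. The push-forward to $A^G(R)$ is
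$\pm\sh$, as in Section 2 of Ref.\ \cite{KS}. Indeed, the torus-fixed flags
correspond to the orderings $\tau$ of type $\bx$. Up to a sign independent
of $\tau$, the numerator of $\zeta_\tau$ is the Euler class of the quotient
of $R$ by the fiber of $Z_\bx$, and its denominator is the Euler class of
the tangent space of the flag variety.

The map from $\bigsqcup_\bx Z_\bx$ to the variety $R^{\mathrm{nil}}$ of
nilpotent representations is proper and surjective. It is therefore
surjective on Chow groups with complex coefficients. Hence
\begin{align}\label{eq:nil}
 \sh(\PP_X)=\operatorname{im}\bigl(A^G(R^{\mathrm{nil}})\to A^G(R)\bigr).
\end{align}

Now let $(\wt R,\wt G)$ belong to $(\Gamma_{\wt T},\wt X)$, and let $(R',G)$
belong to $(\Gamma',X)$. Let $O\subset\wt R$ be the open set on which all
arrows (a) are isomorphisms. Then $O=\wt G\times_GR'$, and the restriction
$A^{\wt G}(\wt R)\to A^{\wt G}(O)=A^G(R')$ is $\res$. Collapsing the arrows
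(a) takes long paths to long paths, since no two of these arrows are
composable, and every path of $\Gamma'$ arises in this way, provided that
the inverses of the arrows (a) are also allowed.

We check that nilpotency is nevertheless the only condition to be compared.
Let $R''\subset R'$ be the closed subvariety with
$O\cap\wt R^{\mathrm{nil}}=\wt G\times_GR''$. Restriction to an open set is
surjective on Chow groups, so by \eqref{eq:nil}
\begin{align}\label{eq:image}
 \res\sh(\PP_{\wt X})=\operatorname{im}\bigl(A^G(R'')\to A^G(R')\bigr).
\end{align}
To identify this image we use a change of coordinates on $R'$. At a doubled
vertex, call the arrows to and from the preceding row {\em left}, and those
to and from the following row {\em right}. Write $\beta$ for the
$t_2$-arrows of kind (d) in doubled rows, and $\beta'$, $\gamma$ for the
arrows (b), (c). A path of $\Gamma'$ comes from a path of $\Gamma_{\wt T}$
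unless it enters a doubled vertex by $\beta'$ or by a right arrow and leaves
it by $\beta$ or by a left arrow. In particular
$R'^{\,\mathrm{nil}}\subset R''$. Moreover, for every pair of boxes occurring
in $D$, exactly one of the two added arrows goes backward in an ordering
$\tau$. Thus $\zeta'_\tau=\pm D\zeta_\tau$, with a sign depending only on the
type of $\tau$, and \eqref{eq:nil} for $\Gamma'$ gives
\[
 \operatorname{im}\bigl(A^G(R'^{\,\mathrm{nil}})\to A^G(R')\bigr)
 =D\cdot\sh(\PP_X).
\]
This proves the inclusion $\res\sh(\PP_{\wt X})\supset D\cdot\sh(\PP_X)$.
The variety $R''$ can be larger than $R'^{\,\mathrm{nil}}$, so this argument
does not give the opposite inclusion. {\em We therefore assert and use only
the inclusion $\supset$ of this proposition.} The equality of ranks is
obtained in Subsection \ref{ss:end} by a separate argument.
\end{proof}

\subsection{}
\begin{Pro}\label{Pro:isometry}
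There is a bijection $Y\mapsto\wt Y$ from the configurations of content $X$
to those of content $\wt X$, and there are nonzero factors $\delta_Y$, with
the following properties.
\begin{enumerate}
\item If $\res\sh(\wt P)=D\sh(P)$, then $c_{\wt Y}(\wt P)=\delta_Yc_Y(P)$.
\item $(-1)^{\nu(\wt Y)}\wt\Theta^*(\wt Y)\,\delta_Y^2
=\pm(-1)^{\nu(Y)}\Theta^*(Y)$, with a sign depending only on $X$.
\end{enumerate}
\end{Pro}
\begin{proof}
The corners $\wt p_i$ are old. So in a configuration $\wt Y$ each new row is
preceded by an old row that is at least as long. If the content is $\wt X$,
the total lengths of these two families of rows agree, and hence the lengths
agree row by row. Deleting the new rows gives the bijection. The point
$\wt Y$ lies on the subspace defined by $\res$.

Let $s$ be the number of $t_2$-arrows of $Y$ in doubled rows. It is the
number of factors of $D$ vanishing at $Y$. Let $D_Y$ be their product, and
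put $\delta_Y=(-1)^sD^*(Y)$.

(1) The $t_3$-arrows of $\wt Y$ are of kinds (c) and (d), so
$\res\Pi_{\wt Y}=(-1)^sD_Y\Pi_Y\ne0$. Compare the terms of this degree in
the Taylor expansions of $\res\sh(\wt P)$ and $D\sh(P)$ at $Y$, using Lemma
\ref{Lem:leading}.

(2) Apply $\res$ to the factors of $\wt\Theta$. The factors of the functions
$\psi_x$, of the arrows (d), and of the differences at old vertices give the
factors of $\Theta$. An arrow (a) from a box to its own twin gives a
vanishing factor, which is omitted. The other arrows (a) cancel the
differences at new vertices. The arrows (b) give the factors of $D^{-1}$,
and the arrows (c) give their negatives. Hence
$\wt\Theta^*(\wt Y)=(-1)^{\deg D-s}\,\Theta^*(Y)\,D^*(Y)^{-2}$. Finally,
$\nu(\wt Y)=\nu(Y)+s+|\wt X|-|X|$.
\end{proof}

\subsection{}\label{ss:end}
Let $\mathcal R$ be the local ring of
$\C[\eta_1,\eta_2,\epsilon_1,\dots,\epsilon_N]$ at the origin, and let
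$\mathcal K$ be its fraction field. Let $E$ be the $\mathcal K$-space with
coordinates indexed by the configurations of content $X$. Give it the
nondegenerate diagonal form of Proposition \ref{Pro:tableaux}. The
{\em standard lattice} $\Lambda\subset E$ is the $\mathcal R$-span of the
vectors $(c_Y(P))_Y$. Then $\mult_T(o_a,X)$ is the rank of the form on
$\Lambda$ modulo the maximal ideal. By Proposition \ref{Pro:isometry} and the
inclusion proved in Proposition \ref{Pro:lattice}, rescaling by the
$\delta_Y$ identifies $\wt E$ with $E$, preserves the form up to sign, and
gives
\begin{align}\label{eq:sandwich}
 \Lambda\subset\wt\Lambda .
\end{align}
Theorem \ref{Th:row} will follow once we show that $\Lambda=\wt\Lambda$.

For this we describe the standard lattices geometrically. Let $\mathfrak M$
be the variety of stable framed representations of dimension $X$ that
satisfy the ADHM equation. Thus a point consists of maps $B_1,B_2$ on $V$ of
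degrees $t_1,t_2$ and maps $I:F\to V$, $J:V\to F$ of degrees $0,-t_3$, where
$F$ has dimension vector $a$. We require that $[B_1,B_2]+IJ=0$ and that
$I(F)$ generates $V$, and we divide by $\prod_xGL(V_x)$. This is a union of
components of a fixed locus in the moduli space of framed sheaves, so it is
smooth. The torus $\mathsf T$ with characters $\eta_1,\eta_2,\epsilon_i$
acts on it, and its fixed points are the configurations of content $X$.
Every oriented cycle of $B_1,B_2$ has positive degree in $T$ and so does not
occur. Hence the closed subvariety $\mathfrak L=\{J=0\}$ is projective. It
parametrizes the graded quotients of $F\otimes\C[B_1,B_2]$ of dimension $X$.

\begin{Lem}\label{Lem:geom}
There are nonzero scalars $\theta_Y\in\mathcal K$ such that multiplication
of the coordinates by the $\theta_Y$ takes $\Lambda$ onto the image of
$A^{\mathsf T}(\mathfrak L)\otimes\mathcal R$ in
$\bigoplus_Y\mathcal K[Y]$ under localization. With $\mathfrak L$ and
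$\wt{\mathfrak L}$ in place of $\Lambda$ and $\wt\Lambda$, the inclusion
\eqref{eq:sandwich} is given by $[Y]\mapsto\pm[\wt Y]$, with a sign
depending only on $X$.
\end{Lem}
\begin{proof}
For a type $\bx$, let $\mathfrak L_\bx$ parametrize the points of
$\mathfrak L$ together with a flag of submodules of type $\bx$. We build it
one box at a time. Let $V$ be a quotient with kernel $\mathcal E$. Adding a
box at $x$ amounts to choosing a one-dimensional quotient of
$\bigl(\mathcal E/(B_1,B_2)\mathcal E\bigr)_x$. By the Koszul complex, this
space is the middle cohomology of
\begin{align}\label{eq:koszul}
 V_{x+t_3}\longrightarrow V_{x-t_1}\oplus V_{x-t_2}\oplus F_x
 \longrightarrow V_x ,
\end{align}
where the second map is surjective. So the next stage is the zero locus, in
a projective bundle, of a section of
$V_{x+t_3}^*\otimes\mathcal O(1)$. Iterated refined pull-back defines a
virtual class on $\mathfrak L_\bx$. Multiply it by $P_\bx$, evaluated on the
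tautological line bundles, and push it forward to $\mathfrak L$.

The fixed points of $\mathfrak L_\bx$ are the standard orderings. By
\eqref{eq:koszul}, adding $b$ to $Y$ contributes to the localization formula
the residue at $z=z_b$ of
\[
 \frac{\prod_{x_{b'}=x}(z-z_{b'})\,
 \prod_{\gamma:\,x\to x_{b'},\ t_3}(z-z_{b'}+\eta_\gamma)}
 {\prod_{\gamma:\,x_{b'}\to x,\ t_1\text{ or }t_2}(z-z_{b'}-\eta_\gamma)\,
 \prod_{a_i=x}(z-\xi(p_i)-\epsilon_i)},
\]
where $b'$ runs over $Y$. Up to a sign depending only on the type, the
product of these residues along $\tau$ is $\theta_Y\zeta_\tau^*(Y)$, where
\[
 \theta_Y=(-1)^{\nu(Y)}\left(
 \frac{\prod_{b\ne b',\,x_b=x_{b'}}(z_b-z_{b'})}
 {\prod_{\gamma:\,x_b\to x_{b'},\ t_1\text{ or }t_2}(z_b-z_{b'}+\eta_\gamma)
 \prod_{x_b=a_i}(z_b-\xi(p_i)-\epsilon_i)}\right)^{\!*}.
\]
Thus $\theta\Lambda$ is the span of the classes obtained from the vacuum by
Hecke correspondences.

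We claim that these classes span $A^{\mathsf T}(\mathfrak L)$. This is the
argument by which H.\ Nakajima \cite{Na} shows that standard modules are
cyclic. Write $\mathfrak L(X)$ for $\mathfrak L$, and let $\varepsilon_x$ be
the dimension of the socle of $V$ at $x$. If $X\ne\emptyset$, every
irreducible subvariety of $\mathfrak L(X)$ lies in some
$\{\varepsilon_x\ge1\}$. So, by induction on $|X|$, it suffices to show that
a class supported on $\{\varepsilon_x\ge k\}$, $k\ge1$, comes from
$\mathfrak L(X-kx)$ modulo classes supported on $\{\varepsilon_x>k\}$. The
stratum $\{\varepsilon_x=k\}$ maps to $\mathfrak L(X-kx)$ by dividing by the
socle at $x$. It is the part over $\{\varepsilon_x=0\}$ of the relative
Grassmannian of $k$-dimensional quotients of the middle cohomology of
\eqref{eq:koszul}. The first map of \eqref{eq:koszul} has as its kernel the
socle at $x+t_3$. Where this socle vanishes, the relative Grassmannian is a
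Grassmann bundle, its virtual pull-back is the flat one, and its Chow group
is spanned by tautological classes times pull-backs. To arrange this
vanishing, order the vertices by their images in
$T\otimes\mathbb Q$, with $t_1>0$, and stratify $\mathfrak L(X)$ by the
first vertex $x$ with $\varepsilon_x>0$ and by $k=\varepsilon_x$. On such a
stratum the socle at $x+t_3<x$ vanishes, and it still vanishes after
dividing by the socle at $x$, because $V_{x-t_1}$ and $V_{x-t_2}$ are
unchanged. The stratum is an open subset of the Grassmann bundle, over the
locus where $\varepsilon_x=\varepsilon_{x+t_3}=0$. A class on the stratum
therefore extends to a combination of tautological classes times pull-backs
from $\mathfrak L(X-kx)$. Its push-forward is supported on
$\{\varepsilon_x\ge k\}$. It differs from the given class by classes on
strata with an earlier vertex, or with the same vertex and larger $k$. Such
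a push-forward is obtained by $k$ steps of one box, since the complete flag
bundle is smooth and proper over the Grassmannian. Induction over the strata
proves the claim.

Finally, cancel factors as in the proof of Proposition \ref{Pro:isometry}
(2). The arrows (c) do not occur in $\theta$, so we obtain
$\wt\theta_{\wt Y}=(-1)^{s+|\wt X|-|X|}\theta_Y/D^*(Y)$. Hence
$\wt\theta_{\wt Y}\delta_Y=(-1)^{|\wt X|-|X|}\theta_Y$, which is the last
assertion.
\end{proof}

It remains to compare $\wt{\mathfrak L}$ with $\mathfrak L$. The framing
$\wt F$ sits at old vertices. So every monomial in
$\wt F\otimes\C[B_1,B_2]$ at a new vertex is divisible by $B_1$. On a
quotient of dimension $\wt X$ the arrows (a) are therefore surjective, and
hence bijective. Use them to identify each new vertex with the preceding old
one. The relation $[B_1,B_2]=0$ then says that the arrows (b) equal the
corresponding $t_2$-arrows (d), and that the remaining arrows commute. This
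is a $\mathsf T$-equivariant isomorphism
$\wt{\mathfrak L}\cong\mathfrak L$ taking $\wt Y$ to $Y$. By Lemma
\ref{Lem:geom} we conclude that $\wt\Lambda=\Lambda$, and Theorem
\ref{Th:row} is proved.
\qed

\appendix
\section{The setting for the usual presentations}
Let $i_1=-1$, $i_2=0$ and $i_3=1$ in $\Z/r$. The currents attached to the
vertex $i$ of the cyclic diagram correspond to the $i$-th component of $S$.

\subsection{The affine Yangian}
Take $S=\Z/r\times\C$ and $t_j=(i_j,h_j)$. In the cyclically symmetric
presentation (see Refs.\ \cite{Ts,BT}) the exchange function is
\[
 \varphi\bigl((i,z),(i',z')\bigr)=
 \prod_{j:\,i_j=i'-i}(z-z'+h_j)\prod_{j:\,i_j=i-i'}(z-z'-h_j)^{-1},
\]
and $\omega$ is a constant multiple of $dz$.

\subsection{The quantum toroidal algebra}
Take $S=\Z/r\times\C^\times$ and $t_j=(i_j,q_j)$. In the presentation of
Refs.\ \cite{FJMM2,FJMM3}, with commuting Cartan currents, the exchange
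function is
\[
 \varphi\bigl((i,z),(i',z')\bigr)=c_{ii'}
 \prod_{j:\,i_j=i'-i}(q_jz-z')\prod_{j:\,i_j=i-i'}(z-q_jz')^{-1},
\]
where the constants satisfy $c_{ii}=c_{ii'}c_{i'i}=1$. Here $\omega$ is a
constant multiple of $dz/z$.

In both cases \eqref{eq:phi} holds. A shift changes only the orders of
$K(u)$ at the punctures, and these play no role above.

\begin{thebibliography}{99}
\bibitem{A1} Arakawa, T.:
{\em Representation theory of superconformal algebras and the
Kac-Roan-Wakimoto conjecture}, Duke Math.\ J.\ 130 (2005), 435--478.
\bibitem{A2} Arakawa, T.:
{\em Representation theory of $\W$-algebras},
Invent.\ Math.\ 169 (2007), 219--320.
\bibitem{AM} Arakawa, T., Molev, A.:
{\em Explicit generators in rectangular affine $\W$-algebras of type $A$},
Lett.\ Math.\ Phys.\ 107 (2017), 47--59.
\bibitem{BFM} Bershtein, M., Feigin, B., Merzon, G.:
{\em Plane partitions with a ``pit'': generating functions and
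representation theory}, Selecta Math.\ 24 (2018), 21--62.
\bibitem{BT} Bershtein, M., Tsymbaliuk, A.:
{\em Homomorphisms between different quantum toroidal and affine Yangian
algebras}, J.\ Pure Appl.\ Algebra 223 (2019), 867--899.
\bibitem{EG} Edidin, D., Graham, W.:
{\em Equivariant intersection theory}, Invent.\ Math.\ 131 (1998), 595--634.
\bibitem{FFJMM} Feigin, B., Feigin, E., Jimbo, M., Miwa, T., Mukhin, E.:
{\em Quantum continuous $\gl_\infty$: tensor products of Fock modules and
$\W_n$-characters}, Kyoto J.\ Math.\ 51 (2011), 365--392.
\bibitem{FJMM1} Feigin, B., Jimbo, M., Miwa, T., Mukhin, E.:
{\em Quantum toroidal $\gl_1$-algebra: plane partitions},
Kyoto J.\ Math.\ 52 (2012), 621--659.
\bibitem{FJMM2} Feigin, B., Jimbo, M., Miwa, T., Mukhin, E.:
{\em Representations of quantum toroidal $\gl_n$},
J.\ Algebra 380 (2013), 78--108.
\bibitem{FJMM3} Feigin, B., Jimbo, M., Miwa, T., Mukhin, E.:
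{\em Branching rules for quantum toroidal $\gl_n$},
Adv.\ Math.\ 300 (2016), 229--274.
\bibitem{GTL} Gautam, S., Toledano Laredo, V.:
{\em Yangians, quantum loop algebras, and abelian difference equations},
J.\ Amer.\ Math.\ Soc.\ 29 (2016), 775--824.
\bibitem{HJ} Hernandez, D., Jimbo, M.:
{\em Asymptotic representations and Drinfeld rational fractions},
Compos.\ Math.\ 148 (2012), 1593--1623.
\bibitem{KT} Kashiwara, M., Tanisaki, T.:
{\em Characters of irreducible modules with non-critical highest weights
over affine Lie algebras}, Representations and quantizations (Shanghai,
1998), 275--296, China High.\ Educ.\ Press, 2000; math/9903123.
\bibitem{KS} Kontsevich, M., Soibelman, Y.:
{\em Cohomological Hall algebra, exponential Hodge structures and motivic
Donaldson-Thomas invariants},
Commun.\ Number Theory Phys.\ 5 (2011), 231--352.
\bibitem{MO} Maulik, D., Okounkov, A.:
{\em Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).
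\bibitem{Mi} Miki, K.:
{\em A $(q,\gamma)$ analog of the $W_{1+\infty}$ algebra},
J.\ Math.\ Phys.\ 48 (2007), 123520.
\bibitem{Na} Nakajima, H.:
{\em Quiver varieties and finite dimensional representations of quantum
affine algebras}, J.\ Amer.\ Math.\ Soc.\ 14 (2001), 145--238;
{\em Quiver varieties and $t$-analogs of $q$-characters of quantum affine
algebras}, Ann.\ of Math.\ 160 (2004), 1057--1097.
\bibitem{Ne} Negu\c{t}, A.:
{\em Category $\mathcal O$ for quantum loop algebras}, arXiv:2501.00724.
\bibitem{Pr} Proch\'azka, T.:
{\em $\W$-symmetry, topological vertex and affine Yangian},
J.\ High Energy Phys.\ 2016, no.\ 10, 077.
\bibitem{SV} Schiffmann, O., Vasserot, E.:
{\em Cherednik algebras, $W$-algebras and the equivariant cohomology of the
moduli space of instantons on $\mathbb A^2$},
Publ.\ Math.\ IH\'ES 118 (2013), 213--342.
\bibitem{Ts} Tsymbaliuk, A.:
{\em The affine Yangian of $\gl_1$ revisited},
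Adv.\ Math.\ 304 (2017), 583--645.
\end{thebibliography}

\medskip
\noindent{\em Correction to the statement of Proposition \ref{Pro:lattice}.}
It should read $\res\sh(\PP_{\wt X})\supset D\cdot\sh(\PP_X)$. Only this
inclusion is proved and used. The equality of lattices needed for Theorem
\ref{Th:row} is proved in Subsection \ref{ss:end}.
\end{document}
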